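# Relative Gromov–Witten Theory of del Pezzo Pairs and Quasi-Modular Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bousseau, Fan, Guo and Wu proved that the $\lambda_g$-integrals over maps to $\mathbb P^2$ maximally tangent to a smooth cubic have quasi-modular generating series. We prove that the virtual classes themselves are quasi-modular, in every genus and with arbitrary insertions. This includes the virtual counts of genus $g$ curves through $g$ points. The result follows from a finite generation theorem that holds for every del Pezzo surface relative to a smooth anticanonical curve, in all curve classes and with all tangency conditions.

## 1. Introduction

Curve counts on K3 surfaces are governed by quasi-modular forms. In primitive classes this was proved for point conditions by Bryan and Leung [BL], and for all insertions by Maulik, Pandharipande and Thomas [MPT]. The logarithmic analogue of a K3 surface is a pair $(S,E)$, with $S$ a del Pezzo surface and $E$ a smooth anticanonical curve. Much less is known for such pairs. Their invariants can be computed one at a time by the algorithm of [MP], and genus zero is well understood [CC, GGR, GRZ].

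In higher genus, the closest result is due to Bousseau, Fan, Guo and Wu [BFGW]. They express the integral of the single class $\lambda_g$, with maximal tangency, through the invariants of the threefold $K_S$. For $S=\mathbb P^2$ they deduce finite generation, quasi-modularity and a holomorphic anomaly equation. The conifold gap for the same series is studied in [LiX]. The insertion $\lambda_g$ is what produces the threefold, so this method does not reach point conditions or other insertions.

In this article we prove finite generation for the whole theory, and quasi-modularity for the whole maximal tangency theory of $\mathbb P^2$.

We first define the series. Let $\mathbb K$ be the $\mathbb Q$-algebra spanned by monomials $Q^\beta$, with $\beta$ an effective class on $S$. For $m\ge1$ put

$$
W_{g,n,m}=\sum_{\beta,\ c\ge0,\ k_i\ge1}\frac{Q^\beta}{c!}\prod_{i=1}^m k_ix_i^{k_i}\ \rho_*\big[\overline M_{g,n}(S/E,\beta,(k_1,\dots,k_m,1^c))\big]^{\rm vir}.
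$$

The maps have connected domain, $n$ interior markings and labelled contact points. The morphism $\rho$ to $\overline M_{g,n+m}\times S^n\times E^m$ forgets the last $c$ contact points. The first factor is omitted if it is unstable. The virtual dimension is $g-1+n+m+c$, so the cohomological degree determines $c$, and the components of $W_{g,n,m}$ lie in $\mathbb K[[x_1,\dots,x_m]]$.

Let $e=E\cdot E$, let $\omega\in H^2(E)$ be the point class, and write $W_{0,0,1}=y(x)+t(x)\omega$. Set

$$
u=\frac1x+y,\qquad T=e\log x+t,\qquad \tilde q=Q^E\exp T,\qquad D=x\frac d{dx},\qquad \varpi=-\frac1{Du}.
$$

Let $\mathcal R\subset\mathbb K((x))$ be the $\mathbb K$-algebra generated by the finitely many components of $W_{0,1,1}$ and by

$$
u,\quad \varpi^{\pm1},\quad \det(u-E*)^{-1},\quad E_2(\tilde q),\quad E_4(\tilde q),\quad E_6(\tilde q).
$$

Here $E*$ is small quantum multiplication on $H^*(S)$, and $E_2,E_4,E_6$ are the Eisenstein series. Let $\mathcal R_m$ be generated by the copies of $\mathcal R$ in $x_1,\dots,x_m$ and by the functions $(u_i-u_j)^{-1}$, where $u_i=u(x_i)$.

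**Theorem (Theorem 4.5).** *For every del Pezzo pair and $2g-2+n+m>0$, all components of $W_{g,n,m}$ lie in $\mathcal R_m$.*

For $\mathbb P^2$ we identify this ring. With $q=\exp(2\pi i\tau)$, the quasi-modular forms for $\Gamma_1(3)$ are generated by

$$
A=\sum_{i,j\in\mathbb Z}q^{i^2+ij+j^2},\qquad B=\frac{E_2(q)+3E_2(q^3)}4,\qquad C=\frac{\eta(\tau)^9}{\eta(3\tau)^3}.
$$

Define $X=q-9q^2+\cdots$ by $q\frac d{dq}\log X=C$.

**Theorem (Theorem 4.6).** *If $2g-1+n>0$, then*

$$
\sum_{d\ge1}X^d\,\rho_*\big[\overline M_{g,n}(\mathbb P^2/E,d,(3d))\big]^{\rm vir}\in H^*\big(\overline M_{g,n+1}\times(\mathbb P^2)^n\times E\big)\otimes\mathbb Q[A,B,C^{\pm1}].
$$

Inserting $n=g$ point classes gives a logarithmic counterpart of the quasi-modularity in [BL].

**Corollary.** *Let $N_{g,d}$ be the virtual number of plane curves of genus $g\ge1$ and degree $d$ that pass through $g$ points and meet a smooth cubic at a single point. Then $\sum_dN_{g,d}X^d\in\mathbb Q[A,B,C^{\pm1}]$.*

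**Example (Appendix A).** For $g=1$, $n=0$ and the insertion $\lambda_1$, the series is $\frac18(A^2/C-1)=\frac{21}8X+\frac{387}8X^2+\cdots$, in agreement with [BFGW].

### Outline of the proof

Section 2 recalls the results we use. In Section 3 we compare relative invariants with the absolute invariants of $S$ carrying the insertions $\prod_{i=0}^{k-1}(E+i\psi)$. These are the classes of Gathmann [Ga], studied as naive tangency conditions by Janda and Yu. For del Pezzo pairs, our comparison gives a formula in all genera of the kind asked for in [JY, Question 1.2].

The main step extends Gathmann's recursion, on the ruled surface over $E$, to all genera and to negative $k$. The negative range lets us sum over all $k$ without truncation. The sum is a differential polynomial in $u$, $T$ and Eisenstein series. In Section 4 we show that the absolute side lies in $\mathcal R_m$, and solve for $W_{g,n,m}$ by induction.

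We identify $\mathcal R$ in modular terms only for $\mathbb P^2$, and we do not prove a holomorphic anomaly equation.

## 2. A brief review of relative invariants and double ramification cycles

Cohomology has rational coefficients, and Koszul signs are understood.

### 2.1 Degeneration and rubber

Let $N$ be the normal bundle of $\iota:E\to S$, and $\xi=c_1(N)=e\omega$. Degeneration to the normal cone replaces $S$ by $S\cup P$, where $P=\mathbb P(N\oplus\mathcal O)$ is glued along the section $P_0$ with normal bundle $N^{-1}$. The other section satisfies $[P_\infty]=[P_0]+\xi$.

We write degeneration formulas [Li] as sums over graphs, each divided by the order of its automorphism group. A vertex stands for the virtual class of connected relative maps to one of three targets:

- $(S,E)$, for an *$S$-vertex*;
- $(P,P_0)$, for a *cap vertex*;
- the non-rigid $(P,P_0\cup P_\infty)$, for a *rubber vertex*.

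An edge of weight $k$ stands for $k$ times the diagonal class $\Delta$ of $E$. A cap or rubber vertex of degree $a$ over $E$ is weighted by $Q^{aE}$. Its class is pushed forward to $\overline M_{g,n}(E,a)$, or to $E$ when $g=0$ and $n\le2$.

Contacts with $P_0$ are *incoming* and contacts with $P_\infty$ are *outgoing*. At a rubber vertex, the outgoing weights exceed the incoming weights by $ea$. A *tube* is a genus zero component with two ends and no interior marking.

Let $\eta$ run over the ways of splitting a map to $(P,P_0)$ into a rubber part and a cap part, both possibly disconnected. We use the following standard facts [Li, Ka, MP].

**(R1)** There is a divisor class $\Delta_\eta$ whose product with the virtual class is the glued class of type $\eta$. Along it, the smoothing parameter of the target is the $k$-th power of that of any gluing node of weight $k$. The smoothing parameter of that node therefore contributes $\Delta_\eta/k$.

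**(R2)** At an interior marking $p$, the class ${\rm ev}_p^*P_0$ is the sum of the $\Delta_\eta$ with $p$ in the rubber part. At a contact point $p$ of order $r$, one has $r\psi_p-{\rm ev}_p^*\xi=\sum_\eta\Delta_\eta$. Here $\psi_p$ is taken on the domain of the map to the expanded target.

**(R3)** Imposing a node away from the singular locus of the expanded target amounts to inserting the diagonal of $P$, minus a correction. The correction is a sum over splittings with both branches in the rubber part, with the diagonal of $E$ inserted [ABPZ, §3].

**Lemma 2.1.** *After push-forward, a splitting contributes only if exactly one connected component of its rubber part is not a tube. That component contributes a rubber vertex, and the tubes may be erased.*

*Proof.* Choose a component that is not a tube. By the dilaton equation we may assume that it has an interior marking. By rigidification [MP, Lemma 2], we may replace the rubber by the rigid $(P,P_0\cup P_\infty)$, with $P_\infty$ inserted at that marking. The product rule now applies to the connected components.

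A tube of weight $k$ gives $1/k$, which cancels its edge factor. Consider any other component without the insertion. All fixed loci of the fibrewise $\mathbb C^*$-action on its moduli space have smaller virtual dimension. The action on $\overline M_{g,n}(E,a)$ is trivial, so localization shows that the push-forward vanishes. ∎

### 2.2 Double ramification cycles of $E$

The class of a rubber vertex is the double ramification cycle ${\rm DR}$ of $(E,N)$. We need three results.

**(D1)** By [JPPZ], ${\rm DR}$ is a sum over stable graphs with at most $g$ edges, and over degrees $a_v$ at their vertices, of boundary strata decorated by monomials in $\psi$ and $\xi$. Each coefficient is a polynomial of degree at most $2g$ in the signed weights $k_i$ of the ends, times Pixton's sum over weightings. By [Sp, Theorem 4.1], the latter is a polynomial in the numbers $\sum_{i\in v}k_i-ea_v$. This polynomial depends only on the graph without its legs and on the exponents at its edges. So the coefficients are polynomials in $(k_i,a_v)$, of degree bounded in terms of $g$ alone.

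**(D2)** Adding an interior marking pulls ${\rm DR}$ back. On a boundary divisor with a genus zero component, ${\rm DR}$ restricts to the fundamental class of that component times the cycle ${\rm DR}$ of the other, with the sum of the weights placed at the node [BHPSS, §0.6].

**(D3)** For any insertions, the generating series over $a$ of the Gromov–Witten classes of $E$ lies in $H^*(\overline M_{g,n})\otimes\mathbb Q[E_2,E_4,E_6]$ [OP].

## 3. Geometry of the ruled surface over $E$

### 3.1 Cap vertices

At an interior marking of a map to $(P,P_0)$, put

$$
\nu_k=\prod_{i=0}^{k-1}({\rm ev}^*P_\infty+i\psi),\qquad k\ge0.
$$

A *stub* is a cap vertex of genus zero with one edge and no marking.

**Lemma 3.1.** *Consider a cap vertex of genus $g$ with $n\ge1$ special points. Let $d$ be its degree against $P_\infty$, that is, $ea$ plus its total incoming weight.*

1. *If it is stable and its insertions $\nu_{k_i}$ have total degree $r$, its class vanishes for $d>2g-1+r$.*
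2. *Without such insertions, it contributes only if it is a stub of weight one, or if $g\ge1$ and $d\le2g-1$. A stub of weight one simply forgets the point to which it is attached.*
3. *If $g=0$ and it has only an edge of weight $j$ and a marking with $\nu_k$, $k\ge1$, its class is $\delta_{jk}[E]/k$.*

*Proof.* The class has dimension $g-1+d+n-r$. A fixed curve has finitely many maps of degree $a$ to $E$ up to translation, so $\dim\overline M_{g,n}(E,a)\le3g-2+n$. This proves (1). Part (2) follows from (1), and from $\dim E=1$ in the unstable cases.

In (3), the class vanishes for $k<j$ by dimension. For $k=j$ it is given by the invariant $\langle k\,|\,\tau_{k-1}({\rm pt})\rangle=1/k!$ of $\mathbb P^1$ [OkP].

Let $k>j$. The class $\nu_k$ is the Euler class of the bundle of $(k-1)$-jets of $\mathcal O(P_\infty)$ at the marking. The marking cannot lie on a component contracted into $P_\infty$. Otherwise two branches would lead from it to the only contact point, creating a loop. So the equation of $P_\infty$ vanishes to order at most $j$ at the marking, and its jet is nowhere zero. ∎

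### 3.2 A recursion in the contact order

Fix the genus $g$, the degree $a$ over $E$, and the markings of a connected map to $(P,P_0)$. Some interior markings may carry insertions $\nu_{k_i}$ with $k_i\ge1$. Add a marking $p$, and suppose that the total number $n$ of markings satisfies $2g-2+n>0$.

Define $M_k\in H_*(\overline M_{g,n}(E,a))$ for $k\in\mathbb Z$ as the class of the following cap vertex:

- for $k\ge0$, the marking $p$ is interior and carries $\nu_k$;
- for $k<0$, the marking $p$ is a contact point of order $-k$.

Define $R_k$ as the sum over connected graphs with the same total data, consisting of one rubber vertex $v$ and cap vertices attached to its outgoing ends. We require that:

- $p$ lies on $v$ with *weight* $k$, meaning that it is outgoing of order $k$, interior, or incoming of order $-k$, according to the sign of $k$;
- the markings with insertions $\nu_{k_i}$ lie on cap vertices;
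- $v$ is stable after its edges to stubs are forgotten.

Let $\bar\psi$ be the cotangent class at $p$ on $\overline M_{g,n}(E,a)$. On a graph in $R_k$, it is the cotangent class of $v$ with its stub edges forgotten. Below, $\xi$ is evaluated at $p$.

**Proposition 3.2.** *For all $k\in\mathbb Z$, one has $M_{k+1}=(\xi+k\bar\psi)M_k+R_k$. Consequently*

$$
M_k=\sum_{j<k}\ \prod_{j<i<k}(\xi+i\bar\psi)\,R_j.\tag{3.1}
$$

*Proof.* Write $\psi_p=\bar\psi+\mathcal Z$. The divisor $\mathcal Z$ is given by the smoothing parameters of the nodes that *cut off* $p$. These are the nodes that separate a genus zero subcurve whose only marking is $p$. By Lemma 2.1, we need only splittings with one rubber vertex $v$. Markings with insertions $\nu_{k_i}$ stay in the cap part, because $P_0P_\infty=0$.

*The case $k=0$.* Use $P_\infty=\xi+P_0$ and (R2). A genus zero rubber vertex with an outgoing end also has an incoming end, which is a marking. Hence, if $v$ were unstable after forgetting stubs, we would have $g=0$ and $n\le2$. So the sum in (R2) is $R_0$.

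*The case $k\ge1$.* We have $\nu_{k+1}=(\xi+k\bar\psi+k\mathcal Z)\nu_k$. A subcurve cut off by a node away from the singular locus of the target has no contact with $P_0$. It would be contracted and unstable, so it does not occur. A subcurve cut off in a splitting contains no rubber component, since that would bring an incoming marking.

The subcurve is therefore a vertex as in Lemma 3.1(3), attached to $v$. As for $k=0$, the vertex $v$ is stable after forgetting stubs. The factor $1/j$ from (R1) cancels the edge factor $j$, and Lemma 3.1(3) gives $k\mathcal Z\nu_k=R_k$.

*The case $k=-r<0$.* By (R2), after push-forward,

$$
(r\bar\psi-\xi)M_{-r}+r\mathcal Z=\sum_\eta\Delta_\eta.
$$

There are four kinds of terms.

(i) The point $p$ lies on a tube. The other end of the tube cuts off $p$ and has weight $r$, so $\Delta_\eta$ appears once on each side. A second node cuts off $p$ only if the adjacent cap vertex has genus zero, no marking and several edges. In that case $\Delta_\eta$ contributes zero by Lemma 3.1(2).

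(ii) The point $p$ lies on $v$, and $v$ is stable after forgetting stubs. No gluing node cuts off $p$. These terms give $R_{-r}$ on the right.

(iii) The point $p$ lies on $v$, which has genus zero and otherwise carries only stubs and one further edge. By dimension there is exactly one stub. Then $r\ge2$, and the further edge has weight $r-1$ and cuts off $p$. These terms give $(r-1)M_{1-r}$ on the right and $rM_{1-r}$ on the left.

(iv) A node away from the singular locus of the target cuts off $p$. Apply (R3). The correction has two rubber components that are not tubes, so it vanishes by Lemma 2.1. The subcurve containing $p$ has virtual dimension $r+1$, and is pushed to $P$ by evaluation at the node. This gives $M_0$ on the left if $r=1$, and zero otherwise.

Adding these terms gives $(r\bar\psi-\xi)M_{-r}+M_{1-r}=R_{-r}$ for every $r\ge1$.

Finally, $M_k=0$ for $k\ll0$ by Lemma 3.1(1). Iterating the recursion gives (3.1). ∎

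### 3.3 A graph sum for the invariants of $S$

For $\delta\in H^*(E)$ and $k\ge1$, define the descendant insertion

$$
\nu_k(\delta)=\iota_*\Big(\delta\prod_{i=1}^{k-1}(\xi+i\psi)\Big).
$$

Let $\langle\cdots\rangle_{g,n}$ denote the Gromov–Witten class of $S$ with $m$ given insertions and $n$ further markings. It is pushed to $\overline M_{g,n+m}\times S^n$ and summed over $\beta$ with weight $Q^\beta$.

An *admissible graph* of type $(g,n,m)$ is a connected graph of total genus $g$ with $n$ interior markings. Its vertices are $S$-vertices, cap vertices, and vertices $v_1,\dots,v_m$, where $v_i$ carries an additional marking $p_i$. Edges run from an $S$-vertex to a $v_i$ or a cap vertex, from $v_i$ to $v_j$ with $i<j$, or from $v_i$ to a cap vertex.

Given nonzero integers $k_i$ and classes $\delta_i$, each $v_i$ is of one of two kinds.

- It is a rubber vertex, stable after forgetting stubs. The marking $p_i$ has some weight $j<k_i$ and carries $\delta_i\prod_{j<l<k_i}(\xi+l\bar\psi)$.
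- It is a *trivial vertex*, with class $\delta_i/k_i$ on $E$. It has only $p_i$ and one edge of weight $|k_i|$. The edge is incoming if $k_i>0$. If $k_i<0$, it is outgoing and does not end at a stub.

Let $Z(k_1,\dots,k_m)$ be the sum over admissible graphs. This sum is finite. Indeed, there are at most $g$ cap vertices other than stubs, each of bounded degree. The number of stubs at any vertex is bounded by dimension. Descending induction on $i$ then bounds all weights at $v_i$.

**Theorem 3.3.** *If all $k_i>0$, then $Z(k_1,\dots,k_m)=\langle\nu_{k_1}(\delta_1)\cdots\nu_{k_m}(\delta_m)\rangle_{g,n}$. Otherwise $Z=0$, except that in type $(0,0,2)$ one has $Z(-k,k)=-\frac1k\int_E\delta_1\delta_2$ for $k>0$.*

*Proof.* Suppose $k_{i+1},\dots,k_m>0$. Let $Z_i$ be the analogous sum in which only $v_1,\dots,v_i$ occur, and each $p_l$ with $l>i$ lies on a cap vertex with insertion $\delta_l\nu_{k_l}$. Then $Z_m=Z$. Also $Z_0$ is the degeneration formula for the stated invariant, because $\iota_*\delta$ specializes to $P_\infty\delta$.

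In a graph for $Z_i$, group $v_i$ with the adjacent cap vertices. By (3.1), the groups with rubber $v_i$ and given stable total data add up to $M_{k_i}$.

If $k_i>0$, this is a stable cap vertex carrying $p_i$. The trivial vertex supplies the unstable one, by Lemma 3.1(3). Thus $Z_i=Z_{i-1}$.

If $k_i<0$, the trivial vertex and its edge factor give $-M_{k_i}$, and the two contributions cancel. There remain the trivial vertices attached to an unstable cap vertex. By Lemma 3.1, these vanish unless that vertex carries some $p_l$ with $k_l=-k_i$. This is the stated exception. ∎

### 3.4 Summation over leaves and contact orders

From now on we exclude the type $(0,0,1)$. A *leaf* is an unmarked $S$-vertex of genus zero, all of whose edges but one end at stubs. The sum over leaves is $y+t\omega$.

Fix $v=v_i$, with marking $p$ and genus $g$. We sum over its degree and over the adjacent leaves and stubs. Let its remaining special points other than $p$ have weights $\kappa_1,\dots,\kappa_r$, now counted positively when incoming and negatively when outgoing. Pair the class of $v$ with a class $\alpha$ on $\overline M_{g,r+1}\times E^r$.

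If $g=0$ and $r=1$, call $v$ *bivalent*, and put $G_{-1}(\delta)=x^{\kappa_1}\int_E\alpha\delta$. Otherwise, for $b\ge0$, put

$$
G_b(\delta)=\sum_{a,\ \text{leaves},\ \text{stubs}}Q^{aE}x^j\int_{\rm DR}\alpha\,\hat\psi^b\,{\rm ev}_p^*\delta\cdot(\text{leaf classes}).
$$

Here $j$ is the weight of $p$, and $\hat\psi$ is pulled back from $\overline M_{g,r+1}$. In each case all other $G_b$ are zero. Only finitely many $G_b$ are nonzero.

The next lemma combines the change of variables $\tilde q$ of [BFGW] with the encoding of double ramification integrals by differential polynomials in [BR].

**Lemma 3.4.** *The series $G_b(\delta)$ is $x^{\kappa_1+\dots+\kappa_r}$ times a polynomial in the $\kappa_i$, in $D^su$ and $D^sT$ for $s\ge1$, and in $E_2(\tilde q),E_4(\tilde q),E_6(\tilde q)$.*

*Proof.* Replace the leaves and stubs by $l$ ends with insertion $\omega$ and $l'$ ends with insertion $1$, with arbitrary integer incoming weights $\mu_h$. Let $Y_{l,l'}$ be the generating series over $a$ of the resulting integrals, in a variable $\mathsf q$.

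By (D1), (D3) and the splitting axiom for $E$, the series $Y_{l,l'}$ is a polynomial in $(\kappa,\mu)$ with quasi-modular coefficients. Its degree is bounded independently of $l$ and $l'$.

By (D2), setting $\mu_h=0$ gives $\mathsf q\partial_{\mathsf q}Y_{l-1,l'}$ at an end of the first kind, and zero at an end of the second kind. Let $Y^*_{l,l'}$ consist of the monomials of $Y_{l,l'}$ divisible by every $\mu_h$. Then

$$
Y_{l,l'}=\sum_{I\subset\{1,\dots,l\}}(\mathsf q\partial_{\mathsf q})^{l-|I|}\,Y^*_{|I|,l'},
$$

where the summand uses the ends in $I$ and all ends of the second kind. By the degree bound, only finitely many $Y^*_{l,l'}$ are nonzero.

The generating series of the ends of the first kind is $t$. That of the second kind is $x^{-1}+y=u$, where $x^{-1}$ comes from the stubs. Since $j=ea+\sum\kappa_i+\sum\mu_h$, we evaluate at $\mathsf q=Q^Ex^e$, and each $\mu_h$ acts as $D$ on its series.

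The ends outside $I$ give $\exp(t\,\mathsf q\partial_{\mathsf q})$, which turns $\mathsf q$ into $\tilde q$. Every other end is differentiated at least once, and $Dt=DT-e$. ∎

Put $\partial=d/du=-\varpi D$ and $\ell=T+e\log u=t+e\log(xu)$. Note that $\ell$ is a power series in $x$. Define

$$
\Phi(\delta)=\sum_b(-\partial)^{b+1}\big(\varpi G_b(\delta)\big),\qquad
\Phi^\sharp(\delta)=\sum_b(-\partial)^{b+1}\big(T\varpi G_b(\delta)\big)-T\Phi(\delta).
$$

Only derivatives of $T$ occur in $\Phi^\sharp$.

Let $V_k(\delta)$ be the contribution of $v$ to $Z$, summed over its degree, leaves and stubs. If $v$ is bivalent, we include the trivial vertex. Put $V(\delta)=\sum_{k\ne0}kV_k(\delta)u^{-k-1}$, and let ${\rm CT}$ denote the constant term in $x$.

**Proposition 3.5.** *One has*

$$
V(\delta)=\Phi(\delta)-\partial\big(\Phi^\sharp(\omega\delta)+\ell\,\Phi(\omega\delta)\big)-u^{-1}\,{\rm CT}\,G_{-1}(\delta).\tag{3.2}
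$$

*Proof.* We first pass from $\hat\psi$ to $\bar\psi$. Their difference is the sum of the divisors on which $p$, a nonempty set $I$ of leaves, and possibly some stubs lie on a genus zero component. Use

$$
\bar\psi^s=\hat\psi^s+(\bar\psi-\hat\psi)\sum_{b+b'=s-1}\hat\psi^b\bar\psi^{b'}
$$

and (D2). The integral of $\bar\psi^{b'}$ over the genus zero factor is $1$ if it has no stubs and $b'=|I|-1$, and is zero otherwise. Summing over $I$ therefore multiplies the insertion at $p$ by $\exp(z(y+t\omega))$, where $z$ records the power of $\bar\psi$.

So the series with insertion $\bar\psi^s\delta$ is the coefficient of $z^s$ in

$$
\exp(zy)\sum_bz^b\big(G_b(\delta)+t\,G_{b-1}(\omega\delta)\big).
$$

The same holds for bivalent $v$, by the same genus zero integral. In that case the coefficient of $z^{-1}$ describes the trivial vertex.

Let $(w)_s$ be the falling factorial, with $(w)_{-1}=1/(w+1)$. For $s=k-1-j$, the insertion at $p$ is $\delta$ times

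$$
(k-1)_s\,\bar\psi^s+e\omega\,\bar\psi^{s-1}\,\partial_\varepsilon(k-1+\varepsilon)_s\big|_{\varepsilon=0}.
$$

For $s=-1$ the first coefficient is $1/k$, as required for the trivial vertex. The second term is then absent, since there is no coefficient of $z^{-2}$.

The binomial theorem and the identity $1+xy=xu$ give, for any Laurent series $G$,

$$
\sum_s(k-1+\varepsilon)_s\,[z^sx^{k-1-s}]\big(z^b\exp(zy)G\big)=(k-1+\varepsilon)_b\,{\rm CT}\big(G\,u^{k-1-b}(xu)^\varepsilon\big).
$$

Now ${\rm CT}f=[u^{-1}](\varpi f)$, by change of variables in the residue. Integrating by parts, the terms $G_b(\delta)$ contribute $[u^{-k-1}]\Phi(\delta)$ to $kV_k(\delta)$. The terms $G_{b-1}(\omega\delta)$ contribute to $V_k(\delta)$ the coefficient of $u^{-k}$ in

$$
\sum_{b\ge0}(-\partial)^b\big((t+e\log x)\varpi G_{b-1}(\omega\delta)\big)+e\log u\ \Phi(\omega\delta)=\Phi^\sharp(\omega\delta)+\ell\,\Phi(\omega\delta).
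$$

This proves (3.2) for the coefficients with $k\neq0$. The coefficient of $u^{-1}$ is zero on both sides. ∎

## 4. Proof of main theorems

The *skeleton* of an admissible graph is obtained by deleting the stubs and the leaves adjacent to the $v_i$, and forgetting all degrees and weights. By Lemma 3.1(2), only finitely many skeletons of each type contribute, and their cap vertices have positive genus.

### 4.1 Genus zero ingredients

Write $z$ for $\psi$ in descendant insertions, and $\langle\cdots\rangle$ for genus zero invariants of $S$. Put

$$
\mathcal N(\delta)=\sum_{k\ge1}k\,\nu_k(\delta)u^{-k-1},\qquad \widetilde{\mathcal N}(\delta)=\mathcal N(\delta)+\partial\big(\ell\,\mathcal N(\omega\delta)\big),
$$

$$
\varphi=\sum_{s\ge0}(-z\partial)^s\frac{\rm pt}u,\qquad
\theta=\sum_{s\ge0}(-z\partial)^s\Big(\frac Eu+e\,{\rm pt}\ \partial\frac{\log u}u\Big).
$$

With $h_s=1+\frac12+\dots+\frac1s$, one has $(-\partial)^s(u^{-1}\log u)=s!\,(\log u-h_s)u^{-s-1}$. It follows that

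$$
\varphi=\sum_k\nu_k(\omega)u^{-k},\qquad \theta=\sum_k\nu_k(1)u^{-k}+e\log u\ \partial\varphi.
$$

Hence

$$
\widetilde{\mathcal N}(\omega)=-\partial\varphi,\qquad \widetilde{\mathcal N}(1)=-\partial(\theta+T\partial\varphi).\tag{4.1}
$$

For odd $\delta$ we have $\mathcal N(\delta)=0$, because $H^3(S)=0$. On both $\varphi$ and $\theta$, lowering the power of $z$ by one acts as $-\partial$.

For $\gamma\in H^*(S)$ define

$$
I^\gamma=\langle\varphi,\gamma,1\rangle,\qquad J^\gamma=\langle\theta,\gamma,1\rangle,\qquad K^\gamma=J^\gamma+T\partial I^\gamma.
$$

Let $w(\gamma|\delta)$ be the pairing of $W_{0,1,1}$ with $\gamma\otimes\delta$, plus the constant $\int_E\gamma\delta$. The string and divisor equations give $w(1|\omega)=1$, $w(1|1)=0$ and $w(E|1)=DT$.

**Proposition 4.1.** *One has*

$$
I^\gamma=\varpi\,w(\gamma|\omega),\qquad J^\gamma+\partial(TI^\gamma)=\varpi\,w(\gamma|1).\tag{4.2}
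$$

*The ring $\mathcal R$ contains $I^\gamma$, $K^\gamma$ and $\partial T$, and is closed under $\partial$ and $D$.*

*Proof.* In type $(0,1,1)$ the vertex $v_1$ is bivalent. It either carries the interior marking or is joined to an $S$-vertex that does. The sum of $G_{-1}(\delta)$ over these two skeletons is $w(\gamma|\delta)$. Theorem 3.3 and (3.2) give

$$
\langle\gamma,\mathcal N(\delta)\rangle=\varpi w(\gamma|\delta)-\partial\big(\ell\varpi w(\gamma|\omega\delta)\big)-u^{-1}\int_E\gamma\delta.
$$

The string equation gives

$$
I^\gamma=u^{-1}\int_E\gamma\omega+\langle\gamma,\mathcal N(\omega)\rangle,\qquad
J^\gamma=u^{-1}\int_E\gamma+\langle\gamma,\mathcal N(1)\rangle+e\,\partial(I^\gamma\log u).
$$

This proves (4.2). Since $\partial T=-\varpi w(E|1)$, the three membership statements follow.

For closure we use the Laplace transform of the quantum differential equation, as in [Du]. Let $\mathfrak dQ^\beta=(E\cdot\beta)Q^\beta$. For $F=\varphi$ or $\theta$, the topological recursion relation and the divisor equation give

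$$
-\partial\langle F,E*\gamma,1\rangle=\mathfrak d\langle F,\gamma,1\rangle-\partial\langle EF,\gamma,1\rangle.
$$

Here $E\varphi=0$ and $E\theta=e\varphi$. For $\gamma$ of complex degree $|\gamma|$, the dimension constraint gives

$$
(\mathfrak d+u\partial)I^\gamma=(|\gamma|-1)I^\gamma,\qquad (\mathfrak d+u\partial)J^\gamma=(|\gamma|-2)J^\gamma+e\,\partial I^\gamma.
$$

Eliminating $\mathfrak d$, we obtain

$$
u\partial I^\gamma-\partial I^{E*\gamma}=(|\gamma|-1)I^\gamma,\qquad u\partial J^\gamma-\partial J^{E*\gamma}=(|\gamma|-2)J^\gamma.\tag{4.3}
$$

Since $\det(u-E*)$ is invertible in $\mathcal R$, we get $\partial I^\gamma\in\mathcal R$ and $\partial J=\mathsf MJ$ for a matrix $\mathsf M$ over $\mathcal R$. The vector $\partial I$ satisfies the same system as $J$. Thus $\partial K=\mathsf MK+\partial T\,\partial I$ has entries in $\mathcal R$.

By (4.2), $\varpi=I^1$ and $\partial T=-K^1/\varpi$, and each $w(\gamma|\delta)$ is a polynomial in $I$, $K$ and $\varpi^{-1}$. So their derivatives lie in $\mathcal R$. Ramanujan's differential equations handle the Eisenstein series. ∎

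**Lemma 4.2.** *If $2g-2+n+m>0$, the components of $\langle\widetilde{\mathcal N}_1(\delta_1)\cdots\widetilde{\mathcal N}_m(\delta_m)\rangle_{g,n}$ lie in $\partial_1\mathcal R_m$. Subscripts indicate the variable.*

*Proof.* Let $\gamma_a,\gamma^a$ be dual bases of $H^*(S)$. The descendant–ancestor formula [KM] replaces an insertion $F(z)$ by

$$
\sum_{j,a}\big\langle[z^{-j}F]_+,\gamma^a,1\big\rangle\,\gamma_a\psi^j,
$$

with $\psi$ now pulled back from $\overline M_{g,n+m}$. Only finitely many $j$ occur. Since $S$ is Fano, its primary classes are polynomial in $Q$.

By (4.1), the coefficients are $-\partial$ applied to $(-\partial)^jI^\gamma$ or to $(-\partial)^jJ^\gamma+T(-\partial)^j\partial I^\gamma$. The last expression differs from $(-\partial)^jK^\gamma$ by terms in which $T$ is differentiated. Both expressions therefore lie in $\mathcal R$. ∎

Two vertices $v_i,v_j$ can be joined either through a two-pointed $S$-vertex or directly. The sum of the two possibilities is

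$$
\Pi(x_1,x_2)=W_{0,0,2}+\sum_{k\ge1}k\,(x_2/x_1)^k\,\Delta.
$$

Write $\Delta=\omega_1+\omega_2-\pi$, with $\pi\in H^1(E)\otimes H^1(E)$.

**Proposition 4.3.** *With $w=w({\rm pt}|\omega)$,*

$$
\Pi=\frac{w(x_2)-w(x_1)}{u_1-u_2}-\big(\omega_1D_1^2+\omega_2D_2^2+\pi D_1D_2\big)\log\big(x_2(u_2-u_1)\big).
$$

*In particular the components of $\Pi$ lie in $\mathcal R_2$, and those with insertion $1$ at the first point lie in $D_1\mathcal R_2$.*

*Proof.* Let $\delta_1,\delta_2$ have positive degree. Theorem 3.3 and (3.2), in type $(0,0,2)$, give

$$
\varpi_1\varpi_2\int_{E^2}\Pi\cdot(\delta_1\otimes\delta_2)=\langle\mathcal N_1(\delta_1),\mathcal N_2(\delta_2)\rangle+\frac{\int_E\delta_1\delta_2}{(u_1-u_2)^2}.\tag{4.4}
$$

By dimension, $\Pi$ has components only in $H^2(E^2)$ and $H^0(E^2)$.

The $H^2$-part comes from curves with just two contact points $p_1,p_2$. The class of the divisor $k_1p_1+k_2p_2$ is determined by $\beta$. So the cycle is supported on a fibre of $(p_1,p_2)\mapsto k_1p_1+k_2p_2$. The components of this fibre are translates of each other, so the cycle is a multiple of $k_1^2\omega_1+k_2^2\omega_2+k_1k_2\pi$ in cohomology. The same is true of $\Delta$, with $(k_1,k_2)=(-k,k)$.

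Thus the $H^2$-part equals $(\omega_1D_1^2+\omega_2D_2^2+\pi D_1D_2)L$, for a series $L$ whose monomials all involve both variables. For odd $\delta_i$, equation (4.4) gives $D_1D_2L=-D_1D_2\log(u_2-u_1)$. The factorization

$$
x_2(u_2-u_1)=\Big(1-\frac{x_2}{x_1}\Big)\Big(1-x_1x_2\frac{y(x_1)-y(x_2)}{x_1-x_2}\Big)
$$

then shows that $L=-\log(x_2(u_2-u_1))$.

For the $H^0$-part we need $\Omega=\langle\partial\varphi_1,\partial\varphi_2\rangle$. It satisfies $(\mathfrak d+u_1\partial_1+u_2\partial_2)\Omega=-\Omega$. The string and divisor equations therefore give

$$
\langle u_2-E,\partial\varphi_1,\partial\varphi_2\rangle=\partial_1\big((u_1-u_2)\Omega\big).
$$

Integrate in $u_1$. There is no constant of integration, since only negative powers of $u_1$ occur. Using [KM] and (4.3), we get

$$
(u_1-u_2)\Omega=\langle u_2-E,\varphi_1,\partial\varphi_2\rangle=I^1(u_1)I^{\rm pt}(u_2)-I^{\rm pt}(u_1)I^1(u_2).
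$$

Now apply (4.2) and (4.4). ∎

### 4.2 Finite generation

Set $\mathcal R_0=\mathbb K$.

**Lemma 4.4.**

1. *The Laurent coefficients at $x_m=0$ of an element of $\mathcal R_m$ lie in $\mathcal R_{m-1}$.*
2. *If $F\in\mathcal R_m$ is a power series, its restriction to $x_m=x_{m-1}$ lies in $\mathcal R_{m-1}$.*
3. *The restriction of $D_1^aD_2^bW_{0,0,2}$ to $x_1=x_2$ has components in $\mathcal R$.*

*Proof.* For (1), expand $(u_m-u_i)^{-1}=\sum_su_i^su_m^{-s-1}$.

For (2), write $F=G/(u_m-u_{m-1})^s$, where $G\in\mathcal R_m$ does not have this denominator. The restriction of $F$ is that of $\partial_m^sG/s!$.

For (3), put $x_2=x_1\exp h$. Since $Du$ is a unit in $\mathcal R$, the components of $\Pi$ lie in $\mathcal R((h))$. The rational function $\sum k(x_2/x_1)^k$ lies in $\mathbb Q((h))$. Subtracting gives the claim. ∎

**Theorem 4.5.** *If $2g-2+n+m>0$, every component of $W_{g,n,m}$ lies in $\mathcal R_m$. If the insertion at the first contact point is $1$, the same holds for $D_1^{-1}W_{g,n,m}$, the series with the factor $k_1$ omitted.*

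*Proof.* We use induction on $2g-2+n+m$.

Multiply the identity of Theorem 3.3 by $\prod k_iu_i^{-k_i-1}$, and sum over all nonzero $k_i$. We work in $\mathbb K((x_1))\cdots((x_m))$, where the sums over weights of edges from $v_i$ to $v_j$ converge. In each variable, apply the operation $F(\delta)\mapsto F(\delta)+\partial(\ell F(\omega\delta))$. The absolute side becomes the class of Lemma 4.2.

On the graph side, the last term of (3.2) vanishes, because a bivalent vertex carries an interior marking only in type $(0,1,1)$. The terms with $\ell$ cancel. So each $v_i$ contributes

$$
\Phi(\delta_i)-\partial\Phi^\sharp(\omega\delta_i).
$$

For bivalent $v_i$ this is $\varpi_iG_{-1}(\delta_i)$. Otherwise, by Lemma 3.4, it is $\partial_i$ applied to $x_i^{\sum\kappa}$ times a polynomial in the edge weights $\kappa$ with coefficients in $\mathcal R$.

Now sum over the weights on each skeleton. An $S$-vertex contributes a series $W_{g',n',m'}$, with one variable for each edge. We combine each direct edge leaving a $v_i$ with the corresponding connection through $W_{0,0,2}$, which gives $\Pi$. The edges then act as follows.

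- At an edge adjacent to $v_i$, a power of $D$ is applied to the edge variable, which is then set equal to $x_i$.
- At an edge adjacent to a cap vertex, one coefficient is extracted. Only finitely many weights and degrees occur there, by Lemma 3.1(2).

The unstable $S$-vertices not absorbed into $\Pi$ are of three kinds. They are copies of $W_{0,1,1}$, copies of $W_{0,0,2}$ with both edges at one $v_i$, or vertices adjacent only to cap vertices. Their contributions lie in $\mathcal R_m$, by definition or by Lemma 4.4(3).

Delete the leaves at cap vertices. The numbers $2g_v-2+{\rm val}(v)$, where the valence includes markings, are then nonnegative and add up to $2g-2+n+m$. They are positive at cap vertices and at non-bivalent $v_i$. An $S$-vertex therefore attains the total in only one skeleton, where it is joined to $m$ bivalent vertices. That skeleton contributes

$$
\varpi_1\cdots\varpi_m\,W_{g,n,m}.
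$$

Every other skeleton contributes an element of $\mathcal R_m$, by induction, Proposition 4.3 and Lemma 4.4. This proves the first assertion.

Now let $\delta_1=1$, and divide the identity by $\varpi_1\cdots\varpi_m$. Since $\varpi^{-1}\partial=-D$, the absolute side and the skeletons with non-bivalent $v_1$ lie in $D_1\mathcal R_m$. In each remaining lower term, $x_1$ occurs only in one factor, which has insertion $1$ there. This factor is $\Pi$ or a stable series covered by the induction. These terms also lie in $D_1\mathcal R_m$.

So the component of $W_{g,n,m}$ equals $D_1F$ with $F\in\mathcal R_m$. Subtracting the coefficient of $x_1^0$ from $F$, which Lemma 4.4(1) allows, gives the second assertion. ∎

### 4.3 Quasi-modularity for $\mathbb P^2$

**Theorem 4.6.** *For $2g-1+n>0$, the components of $\sum_{d\ge1}X^d\rho_*[\overline M_{g,n}(\mathbb P^2/E,d,(3d))]^{\rm vir}$ lie in $\mathbb Q[A,B,C^{\pm1}]$.*

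*Proof.* Let $H$ be the class of a line and $Q=Q^H$. Givental's formula [Gi] gives

$$
\langle z^{3d}{\rm pt},1,1\rangle_d=\frac1{d!^3},\qquad \langle z^{3d+1}H,1,1\rangle_d=-\frac{3h_d}{d!^3}.
$$

Put $s=Q/u^3$ and $c_d=(3d)!/d!^3$. The identities $I^1=\varpi$ and $J^1=-\partial(T\varpi)$ from (4.2) become

$$
u\varpi=\sum_dc_ds^d,\qquad \tilde q=q^3,\qquad\text{where}\quad q=s\exp\frac{3\sum_dc_d(h_{3d}-h_d)s^d}{\sum_dc_ds^d}.
$$

This $q$ is the nome of Ramanujan's cubic theory. By [BBG],

$$
\sum_dc_ds^d=A,\qquad 27s=1-\frac C{A^3},\qquad q\frac{d}{dq}\log s=\frac CA.
$$

Since $D\log s=3/(u\varpi)$, we obtain

$$
u\varpi=A,\qquad 27Q\varpi^3=A^3-C,\qquad D=\frac3C\,q\frac d{dq},\qquad DT=\frac9C.\tag{4.5}
$$

In particular $Qx^3=X$.

We claim that $\mathcal R$ is contained in $\mathcal S=\mathbb Q[Q,u,\varpi^{\pm1},B,C^{-1}]$. By (4.5), $\mathcal S$ contains $A$ and $C$. It therefore contains $E_2,E_4,E_6$ at $q^3$, and $\det(u-E*)^{-1}=(u^3-27Q)^{-1}=\varpi^3/C$. It is closed under $D$, because $A^3-C=27\eta(3\tau)^9/\eta(\tau)^3$ has a quasi-modular logarithmic derivative.

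The divisor equation gives $w(H|1)=DT/3$ and $w(H|\omega)=(u+Du)/3$. Hence $I^H,K^H\in\mathcal S$. Equations (4.3) give

$$
3\partial I^{\rm pt}=u\partial I^H,\qquad I^{\rm pt}=u\partial I^{\rm pt}-3Q\partial\varpi,\qquad \partial(3J^{\rm pt}-uJ^H)=0.
$$

Thus $I^{\rm pt}\in\mathcal S$, and $3K^{\rm pt}-uK^H$ is constant. With (4.2), this proves the claim.

Give $x$ degree $-1$ and $Q$ degree $3$. Then $u$ and $\varpi$ are homogeneous of degrees $1$ and $-1$, while $B$ and $C$ have degree $0$. A monomial of degree zero in $Q,u,\varpi^{\pm1}$ has the form $(Q\varpi^3)^i(u\varpi)^j$. By (4.5), the degree zero part of $\mathcal S$ is $\mathbb Q[A,B,C^{\pm1}]$.

The part of $W_{g,n,1}$ with $c$ forgotten contact points has degree $c$. So Theorem 4.5 proves the assertion when the insertion at the contact point is $1$.

Insertions of positive degree there give zero. Indeed, the contact point $p$ satisfies $\mathcal O_E(3d\,p)\cong\mathcal O_E(d)$, so it takes only finitely many values. ∎

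## Appendix A. Some explicit formulae

We work out two cases of the identity in the proof of Theorem 4.5, both for $\mathbb P^2$ in type $(1,0,1)$. They are not used above.

**The insertion $\lambda_1$, with $\delta=1$.** The class $\lambda_1$ vanishes on graphs with a loop, and against the genus one rubber and cap classes. Only the main term remains. On the absolute side only constant maps contribute to the ancestor invariants, so

$$
\varpi\int\lambda_1W_{1,0,1}=-\frac{\chi(\mathbb P^2)}{24}\,\partial K^{\rm pt}.
$$

By Section 4.3, $K^H=3\varpi A/C$, and $K^{\rm pt}-A^2/C$ is constant. Therefore

$$
\sum_{d\ge1}X^d\int_{[\overline M_{1,0}(\mathbb P^2/E,d,(3d))]^{\rm vir}}\lambda_1=\frac18\Big(\frac{A^2}C-1\Big).
$$

This is the derivative of the genus one formula of [BFGW].

**No Hodge insertion, with $\delta=\omega$.** The main term vanishes. The genus zero vertex with a loop has $G_0(\omega)=-\frac12\partial w$, and the genus one vertex has $G_0(\omega)=-\frac1{24}E_2(\tilde q)D^2u$. After one integration, the identity reads

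$$
12\,\varpi\,\partial w+E_2(q^3)\,\varpi D^2u=A+\tfrac13u\,\partial A.
$$

Here

$$
\varpi\,\partial w=-s-30s^2-822s^3-\cdots,\qquad \varpi D^2u=1+12s+270s^2+6528s^3+\cdots.
$$

Both sides begin $1-90s^2-3360s^3$. The coefficient of $s^3$ includes the first contribution from covers of $E$.
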